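\documentclass[12pt, a4paper]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\title{Every manifold is stably a leaf\\ of a codimension one foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Tset}{\mathbb{T}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\maketitle

\begin{abstract}
We prove that the product of any connected smooth $d$-manifold with $\Rset^k$, $k\geq 5d+14$, is diffeomorphic to a leaf of a $C^0$ codimension one foliation of a closed manifold. We also prove that every connected countable finite-dimensional CW complex has the homotopy type of such a leaf. In particular, there are simply connected leaves with one end that are non-periodic in homotopy.
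\medskip

\noindent{\bf keywords:} codimension one foliations, realization of leaves, non-periodic manifolds, left-orderable groups, Kan--Thurston theorem
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines which manifolds are leaves in codimension one up to multiplication by a Euclidean space: all of them are. By a {\bf leaf} we always mean a leaf of a codimension one foliation of a closed manifold. The foliations that we construct have smooth leaves and are transversely of class $C^0$.

\begin{theoA}
Let $V$ be a connected smooth manifold without boundary, of dimension $d\geq 1$. For every $k\geq 5d+14$, the manifold $V\times\Rset^k$ is diffeomorphic to a leaf.
\end{theoA}

\begin{theoB}
Every connected countable CW complex of dimension at most $d$, where $d\geq1$, is homotopy equivalent to a proper leaf of dimension $2d+6$ without holonomy.
\end{theoB}

Conversely, any manifold has the homotopy type of a countable finite-dimensional complex. Thus Theorem B describes the homotopy types of leaves completely.

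The classical non-leaves are recognized by their homotopy invariants. Ghys \cite{Gh} and Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT} used the fundamental group, and Souza and Schweitzer \cite{SS} used $\pi_2$. In the terminology of \cite{SS}, a simply connected manifold is {\bf non-periodic in homotopy} in dimension $2$ if $\pi_2$ is a direct sum of cyclic groups of odd prime power order, and infinitely many orders occur a finite nonzero number of times. It is proved there that an infinite connected sum of closed manifolds with this property is not a leaf of any $C^0$ foliation, and it is asked whether a leaf can have an isolated non-periodic end. Our theorems show that, in this same class of foliations, no homotopy invariant is an obstruction by itself. They also answer the question affirmatively for this notion of non-periodicity.

\begin{coro}\label{cor}
1. Every countable group is the fundamental group of a leaf.

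2. There is a simply connected leaf with exactly one end whose second homotopy group is the direct sum of the groups $\Zset_p$, one for each odd prime $p$. Every neighborhood of the end contains a deformation retract of the leaf.

3. There is a manifold $V$ that is not homeomorphic to a leaf, although $V\times\Rset$ is.
\end{coro}

\noindent{\bf History.} Sondow \cite{So} asked in 1975 which manifolds are leaves of foliations of compact manifolds. Cantwell and Conlon \cite{CC} realized all surfaces in codimension one, and the first non-leaves, of dimension $3$, are those of \cite{Gh,INTT}. Simply connected non-leaves were found by Attie and Hurder \cite{AH} in dimension $6$ and by Souza and Schweitzer \cite{SS} in dimension $5$. Meni\~no Cot\'on and Schweitzer \cite{MS1,MS2} found exotic smoothings of $4$-manifolds that are not leaves. In the positive direction, \cite{AH} contains non-leaves that are homotopy equivalent to one particular periodic leaf. Meni\~no Cot\'on \cite{Me} realized certain two-ended manifolds in which two fixed pieces are arranged in an aperiodic order. \'Alvarez L\'opez and Barral Lij\'o \cite{AB} realized all manifolds of bounded geometry in compact foliated spaces, which need not be manifolds and have no restriction on their transversals. We know of no earlier result that realizes arbitrary homotopy types in codimension one.

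Our main tool is a version of the Kan--Thurston theorem \cite{KT} adapted to actions on the line (Theorem C). It expresses any homotopy type as a covering space of a fixed finite complex, with a single finite acyclic complex coned off. The sheets of the covering carry an invariant order, so a thickening of the covering is a leaf of a suspension. The cone is then inserted by one surgery. The proof of Theorem C follows the inductive scheme of Baumslag, Dyer and Heller \cite{BDH} and Maunder \cite{Mau} (see also Leary \cite{Le}), and it uses the orders on trees of Dicks and \v{S}uni\'c \cite{DS,ADS}. Two things have to be added to that scheme: the invariant order, and the fact that one cone suffices even for an infinite complex.

Section \ref{results} contains the definitions and the statements of the intermediate results. Theorem C is proved in Sections \ref{gluing}--\ref{patterned}. Section \ref{surgery} passes from complexes to manifolds, and Section \ref{leaves} constructs the foliations and proves Theorems A and B.

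Two questions are left open. Do Theorems A and B hold for $C^1$ or $C^2$ foliations? Our method does not address this, since it makes finitely generated perfect groups act on a compact interval, and Thurston's stability theorem \cite{Th} forbids such $C^1$ actions. And what is the least $k$ in Theorem A? We have not tried to optimize the bound.

\section{Convex maps, blocks, and results}\label{results}

\begin{defi}
A subgroup $H$ of a group $\Gamma$ is {\bf convex} if the set $\Gamma/H$ has a total order that is invariant under $\Gamma$.
\end{defi}

These are the left relatively convex subgroups of \cite{ADS}. Conjugates of convex subgroups are convex, and a group is left-orderable exactly when its trivial subgroup is convex.

All complexes below are countable CW complexes, possibly disconnected or empty. Maps along which we glue are taken to be cellular. A complex is aspherical if each of its components is.

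\begin{defi}
A map $A\to B$ is {\bf convex} if $A$ and $B$ are aspherical and, for every base point of $A$, the induced homomorphism of fundamental groups is injective with convex image.
\end{defi}

\begin{prop}\label{calculus}
1. A composition of convex maps is convex.

2. If $A\to B$ and $A\to C$ are convex, then so are the inclusions of $B$ and $C$ in the double mapping cylinder $B\cup_A C$.

3. A regular covering of an aspherical complex, connected or not, is convex if its deck group is left-orderable.

4. Let $A_i\subset B_i$ be increasing sequences of complexes. If all the inclusions $A_i\subset A_{i+1}$, $B_i\subset B_{i+1}$ and $A_i\subset B_i$ are convex, then so is $\bigcup A_i\subset\bigcup B_i$.
\end{prop}

By the first assertion, a group with a left-orderable convex subgroup is left-orderable. By the second, free groups are left-orderable and their free factors are convex.

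The whole construction is built from one small complex. Here acyclic means having the integral homology of a point.

\begin{prop}\label{Qexists}
There is a finite acyclic $2$-complex $Q$ with a convex map $a:S^1\to Q$ whose class normally generates $\pi_1(Q)$.
\end{prop}

We fix $Q$ and $a$ from now on. Note that $Q$ is aspherical and that $\pi_1(Q)$ is infinite and left-orderable.

\begin{defi}
A {\bf block} is a finite acyclic complex $A$ together with a convex map $Q\to A$ whose image normally generates $\pi_1(A)$.
\end{defi}

If $H\subset\pi_1(Y)$ is a subgroup, $Y_H$ denotes the corresponding covering space of $Y$.

\begin{theoC}
For every $d\geq1$ there is a finite connected aspherical complex $Y$ of dimension at most $d+2$ with the following property. For every connected countable complex $K$ of dimension at most $d$, there are a convex subgroup $H\subset\pi_1(Y)$ and a map $j:Q\to Y_H$ such that $K$ is homotopy equivalent to $Y_H\cup_j\Cone(Q)$.
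\end{theoC}

\begin{defi}
A {\bf compact modification} of a smooth manifold $W$ is a manifold $(W\setminus\Int C)\cup_{\partial C}C'$, where $C\subset \Int W$ is a compact submanifold of codimension zero and $C'$ is a compact smooth manifold with $\partial C'=\partial C$.
\end{defi}

The next result connects Theorem C with foliations.

\begin{prop}\label{foliation}
Let $N$ be a compact connected smooth manifold with nonempty boundary, let $H\subset\pi_1(N)$ be convex, and let $L$ be a connected compact modification of $(\Int N_H)\times\Rset$. Then $L\times\Rset^b$ is diffeomorphic to a leaf for every $b\geq0$. For $b=0$ this leaf is proper and has no holonomy.
\end{prop}

\section{Gluing along convex maps}\label{gluing}

The following lemma is due to Antol\'{\i}n, Dicks and \v{S}uni\'c \cite{ADS}. We recall its proof, which comes from \cite{DS}.

\begin{lemma}\label{tree}
Let $\Gamma$ act on a tree without inversions, and suppose that the stabilizer of each edge is convex in the stabilizers of its two endpoints. Then every vertex stabilizer is convex in $\Gamma$.
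\end{lemma}

\begin{proof}
Orient the edges invariantly. For a vertex $v$, each orbit of its stabilizer $\Gamma_v$ on the set of edges at $v$ has an invariant order. Ordering the set of these orbits arbitrarily, we get a $\Gamma_v$-invariant order on all the edges at $v$. Do this for one vertex in each $\Gamma$-orbit and transport the result by $\Gamma$.

Let $x\neq y$ be vertices, and let $e_1,\dots,e_m$ be the geodesic from $x$ to $y$. Count $+1$ for each edge traversed according to its orientation and $-1$ for each other edge. At each intermediate vertex count $+1$ if $e_i<e_{i+1}$ and $-1$ otherwise. The total $r(x,y)$ is odd and $\Gamma$-invariant, and $r(y,x)=-r(x,y)$. For three distinct vertices, all terms of $r(x,y)+r(y,z)+r(z,x)$ cancel except those at the median. What remains is either a single term or three terms that are not all equal, so the sum is $\pm1$. Hence $r(x,y)>0$ and $r(y,z)>0$ imply $r(x,z)>0$. Declaring $x<y$ when $r(x,y)>0$ therefore defines an invariant total order on the vertices.
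\end{proof}

\begin{proof}[Proof of Proposition \ref{calculus}]
1. Let $H\subset H'\subset\Gamma$, each convex in the next. Translating the invariant order of $H'/H$ gives a well-defined order on each fiber of $\Gamma/H\to\Gamma/H'$. Order $\Gamma/H$ first by the image in $\Gamma/H'$ and then within fibers.

2. Each component of $B\cup_AC$ is a graph of aspherical spaces with injective edge homomorphisms. So it is aspherical, and the vertex groups inject in its fundamental group \cite{SW}. Apply Lemma \ref{tree} to the Bass--Serre tree.

3. The fundamental group of a component of the covering is a normal subgroup whose quotient embeds in the deck group.

4. The unions are aspherical, since a sphere has compact image. For a fixed base point we have increasing unions of groups $H=\bigcup H_i$ and $\Gamma=\bigcup\Gamma_i$, with $H_i$ convex in $\Gamma_i$. Choose invariant orders on the sets $\Gamma_i/H_i$ and a non-principal ultrafilter on the indices. Put $gH<g'H$ if $gH_i<g'H_i$ for almost all $i$. This is a well-defined invariant total order.
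\end{proof}

\section{Construction of blocks}\label{blocks}

Let $P$ be the presentation complex of
$$\langle\, a,x,y \mid axa^{-1}=x^2,\ aya^{-1}=y^2\,\rangle .$$
It is the mapping torus of a $\pi_1$-injective self-map of a graph, so it is aspherical. The group $\pi_1(P)$ is normally generated by $a$. Moreover $H_1(P)\approx\Zset$ is generated by $a$, and $H_2(P)=0$. Let $c=[x,y]$, let $R$ be the wedge of two circles, and let $R\to P$ send the circles to $a$ and $c$.

\begin{lemma}\label{Pconvex}
The map $R\to P$ is convex.
\end{lemma}

\begin{proof}
Write $D=\Zset[1/2]$. Then $\pi_1(P)=(D*D)\rtimes\langle a\rangle$, where $a$ acts by doubling on both factors. Let $\Lambda$ be the kernel of $D*D\to D\times D$. The group $\pi_1(P)$ acts on $D\times D$ by translations and doubling, preserving the lexicographic order. The stabilizer of the origin is $\Lambda\rtimes\langle a\rangle$, which is therefore convex.

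The group $\Lambda$ is free on the commutators $[u,v]$, with $u$ and $v$ nontrivial elements of the first and second factors. Conjugation by $a$ sends $[u,v]$ to $[2u,2v]$, so $\langle a\rangle$ permutes this basis freely. It follows that $\Lambda\rtimes\langle a\rangle$ is free on $a$ and one element from each orbit. Thus $a$ and $c$ freely generate a free factor of it, and free factors are convex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Qexists}]
We imitate the construction of Higman's group \cite{Hi}. Take a second copy $P'$ of $P$, with loops $a'$ and $c'$. Let $Q=P\cup_RP'$, where the two circles of $R$ go to $(a,c)$ in $P$ and to $(c',a')$ in $P'$. The map $H_1(R)\to H_1(P)\oplus H_1(P')$ is an isomorphism, so $Q$ is acyclic by the Mayer--Vietoris sequence. Killing $a$ kills $\pi_1(P)$, hence $c=a'$, hence $\pi_1(P')$. Finally, $a$ is the composition of the convex maps $S^1\to R\to P\to Q$.
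\end{proof}

The next lemma is a substitute for attaching a $2$-cell.

\begin{lemma}\label{kill}
Let $Z$ be a finite connected complex, let $a:S^1\to Z$ be convex, and let $s$ be any loop with the same base point. There is a convex inclusion $Z\subset Z'$, obtained by adding finitely many cells of dimension at most $2$, such that
$$H_*(Z')\approx H_*(Z\cup_sD^2)\quad\text{and}\quad
\pi_1(Z')/\langle\!\langle a\rangle\!\rangle=\pi_1(Z)/\langle\!\langle a,s\rangle\!\rangle ,$$
compatibly with the inclusions of $Z$.
\end{lemma}

\begin{proof}
Wedge a circle $t$ to $Z$. The complex $Z\vee S^1$ is the union of $Z$ and $R$ along the convex circle $a$. Hence both $Z\to Z\vee S^1$ and the map $R\to Z\vee S^1$ given by $(a,t)$ are convex. There is an automorphism of $\pi_1(Z)*\langle t\rangle$ that fixes $\pi_1(Z)$ and sends $t$ to $st$. So the map given by $(a,st)$ is convex too.

Let $Z'$ be obtained by gluing a copy of $P$ along each of these two maps. The inclusion $Z\subset Z'$ is convex by Lemma \ref{Pconvex} and Proposition \ref{calculus}. The homology of $(P,R)$ is $\Zset$ in degree $2$, generated by a class with boundary $c$. So in homology we have attached $2$-cells along $t$ and $st$. Killing $a$ kills both copies of $\pi_1(P)$, and its only further effect is to impose $t=st=1$.
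\end{proof}

For a subcomplex $B\subset A$, the {\bf double} of $A$ along $B$ is the double mapping cylinder $A\cup_BA$. The first step in the following proof is the doubling trick of \cite{BDH}.

\begin{lemma}\label{double}
Let $A$ be a block and $B\subset A$ a convex subcomplex. There is a convex map from the double $A\cup_BA$ to a block $A'$, which takes the distinguished map $Q\to A$ of the first copy to that of $A'$. Moreover $\dim A'\leq\max(\dim A,\dim B+2,3)$. If $B$ is empty, one can take $A'=A$ and the folding map.
\end{lemma}

\begin{proof}
Fix a vertex $q\in Q$ and put $Z=A\cup(B\times Q)$, identifying $B$ with $B\times\{q\}$. The inclusion $B\to B\times Q$ is a convex homology equivalence. So $Z$ is acyclic, and $A$ and $B\times Q$ are convex in $Z$.

Map $Z$ to $Q$ by the projection on $B\times Q$ and the constant $q$ on $A$. Pulling back the universal covering $\widetilde Q$ gives a covering $\widehat Z\to Z$, which is convex by Proposition \ref{calculus}(3). The complex $\widehat Z$ consists of $B\times\widetilde Q$ and one copy of $A$ for each lift of $q$. An arc in $\widetilde Q$ joining two lifts of $q$ determines a copy of $A\cup_BA$ in $\widehat Z$. Since $\widetilde Q$ is contractible, $\widehat Z$ is obtained up to homotopy from this double by gluing further copies of $A$ along $B$. Hence $A\cup_BA\to\widehat Z$ is convex, and so is $A\cup_BA\to Z$.

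It remains to enlarge $Z$ to a block. Let $B_1,\dots,B_m$ be the components of $B$, and let $Q_i=\{\ast\}\times Q\subset B_i\times Q$. The group $\pi_1(B_i)$ is left-orderable, being a subgroup of $\pi_1(A)$, so $Q_i$ is convex in $Z$. The group $\pi_1(Z)$ is generated by $\pi_1(A)$ and the groups $\pi_1(Q_i)$. For each $i$, attach a cylinder $Q\times[0,1]$ with one end on $Q_i$ and the other on the distinguished map $Q\to A$. The inclusion of $Z$ in the resulting complex $Z_1$ is convex by Proposition \ref{calculus}(2).

Let $s_i$ be a loop that crosses the $i$th cylinder once and misses the others. As $Z$ and $Q$ are acyclic, the reduced homology of $Z_1$ is concentrated in degree $1$ and has the $s_i$ as a basis. Killing $a$ kills $\pi_1(A)$ and each $\pi_1(Q_i)$, so $\pi_1(Z_1)/\langle\!\langle a\rangle\!\rangle$ is generated by the $s_i$. Apply Lemma \ref{kill} successively to $s_1,\dots,s_m$. The result is an acyclic complex $A'$ whose fundamental group is normally generated by $a$, and in which $Z$ is convex. The last two assertions are clear from the construction.
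\end{proof}

\section{Complexes patterned on a simplicial complex}\label{patterned}

We now replace each simplex of a simplicial complex by a block.

\begin{defi}\label{pattern}
A complex {\bf patterned on} a countable simplicial complex $K$ is a complex $E(K)$ with a finite subcomplex $E(\tau)$ for each closed simplex $\tau$. We write $E(J)=\bigcup_{\tau\subset J}E(\tau)$ for every subcomplex $J\subset K$, and we require:
\begin{enumerate}
\item $E(J\cap J')=E(J)\cap E(J')$, and $E(w)$ is a copy of $Q$ for each vertex $w$;
\item each inclusion $E(\partial\tau)\subset E(\tau)$ is convex;
\item each $E(\tau)$ is acyclic, and its fundamental group is normally generated by $\pi_1(E(w))$ for every vertex $w$ of $\tau$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{sub}
For every subcomplex $J\subset K$, the inclusion $E(J)\subset E(K)$ is convex. In particular, $E(K)$ is aspherical.
\end{lemma}

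\begin{proof}
For finite $K$ we use induction on the number of simplices, and we may assume $J\neq K$. Choose a maximal simplex $\tau$ of $K$ that is not in $J$, and let $K'$ be the complement of its interior. By induction, $E(J)$ and $E(\partial\tau)$ are convex in $E(K')$. Since $E(K)$ is the union of $E(K')$ and $E(\tau)$ along $E(\partial\tau)$, the inclusion $E(K')\subset E(K)$ is convex, and we compose. The infinite case follows from Proposition \ref{calculus}(4).
\end{proof}

As simplices are contractible, there is a map $p:E(K)\to K$ that carries each $E(\tau)$ into $\tau$, and it is unique up to homotopy.

\begin{lemma}\label{plus}
If $K$ is connected and $w$ is a vertex, then $p$ extends, by the constant $w$ on the cone, to a homotopy equivalence $E(K)\cup\Cone(E(w))\to K$.
\end{lemma}

\begin{proof}
The complexes $E(\tau)$ are connected. So the coverings of $E(K)$ that are trivial over every $E(\tau)$ are exactly the pullbacks of the coverings of $K$. In other words, $p$ is onto on fundamental groups, with kernel normally generated by the groups $\pi_1(E(\tau))$. Apply condition (3) first along the edges of $K$ and then to all simplices. This shows that the kernel is normally generated by $\pi_1(E(w))$ alone. Thus the extended map is an isomorphism on $\pi_1$.

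A local system on $K$ pulls back to a constant system on each $E(\tau)$, and $E(\tau)$ is acyclic. By the Mayer--Vietoris sequence, induction, and passage to the limit, $p$ is an isomorphism on homology with any such coefficients. Coning off the acyclic complex $E(w)$ does not change these groups. Whitehead's theorem completes the proof.
\end{proof}

Call a simplicial complex {\bf colored} if each vertex has a color in $\{0,\dots,d\}$ and the vertices of each simplex have distinct colors. The barycentric subdivision of a complex of dimension at most $d$ is colored.

\begin{prop}\label{functor}
To each countable colored complex $K$ one can assign a complex $E(K)$ patterned on $K$, functorially for color-preserving simplicial maps, so that $\dim E(\sigma)\leq\dim\sigma+2$ for every simplex $\sigma$.
\end{prop}

\begin{proof}
Following Maunder \cite{Mau}, we treat $K$ and its cone $oK$, with apex $o$, at the same time. The colors identify each $k$-simplex $\sigma$ with the standard simplex $\Delta^k$. So it is enough to construct models $E(\Delta^k)$ and $E(o\Delta^k)$, of dimensions at most $k+2$ and $k+3$, and to glue copies of them along their faces.

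Put $E(o)=Q$. Let $k\geq0$, and suppose that the models have been constructed in dimensions less than $k$. Then we have
$$B=E(\partial\Delta^k)\ \subset\ A=E(o\,\partial\Delta^k),$$
of dimensions at most $k+1$ and $k+2$. For $k=0$ these are $\emptyset$ and $Q$. By Lemma \ref{sub}, $B$ and all the complexes $E(w)$ are convex in $A$. A cone is contractible, so Lemma \ref{plus} shows that $A$ is acyclic and that $\pi_1(A)$ is normally generated by $\pi_1(E(w))$ for each vertex $w$ of the cone. Thus $A$ is a block, with distinguished subcomplex $E(o)$.

Define $E(\Delta^k)$ to be the mapping cylinder of the inclusion of $B$ in a new copy of $A$. By what we have just said, it satisfies the conditions of Definition \ref{pattern}. The boundary of $o\Delta^k$ is $o\,\partial\Delta^k\cup\Delta^k$, so the complex patterned on this boundary is the double $A\cup_BA$. Define $E(o\Delta^k)$ to be the mapping cylinder of the map $A\cup_BA\to A'$ of Lemma \ref{double}. It satisfies condition (2), it is acyclic, and its fundamental group is normally generated by $\pi_1(E(o))$. For $k=0$ it is a cylinder $Q\times[0,1]$. Consequently, for every $k$ and every vertex $w$ of $\Delta^k$, the inclusion of $E(w)$ is homotopic to that of $E(o)$, and condition (3) holds. The dimension bounds follow from Lemma \ref{double}.
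\end{proof}

For Theorem A we need to keep track of a vector bundle, so we prove Theorem C in a slightly stronger form.

\begin{prop}\label{universal}
Let $G$ be a finite connected colored complex. There are a finite connected aspherical complex $Y$, of dimension at most $d+2$, and a map $\pi:Y\to G$ with the following property. Let $K$ be a connected countable colored complex and $f:K\to G$ a color-preserving simplicial map. Then there are a convex subgroup $H\subset\pi_1(Y)$ and a homotopy equivalence $E(K)\to Y_H$ whose composition with $Y_H\to Y\to G$ is homotopic to $f\circ p$.
\end{prop}

\begin{proof}
Let $\widehat G$ be the colored complex whose vertices are the pairs $(g,i)$, with $g$ a vertex of $G$ and $i\in\Zset$. Its simplices are the sets of vertices that project injectively onto a simplex of $G$. Let $\Zset^{d+1}$ act on $\widehat G$, the $\ell$th factor translating the second coordinate of the vertices of color $\ell$. The quotient is $G$. The stabilizer of a $k$-simplex is a direct factor of rank $d-k$, and it fixes the simplex pointwise. By functoriality the group acts on $E(\widehat G)$. Put
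$$Y'=\bigl(\Rset^{d+1}\times E(\widehat G)\bigr)/\Zset^{d+1},$$
and map $Y'$ to $G$ by $Y'\to E(G)\to G$. The space $Y'$ is connected and aspherical, and $E(\widehat G)\to Y'$ is convex by Proposition \ref{calculus}(3).

The action on $E(\widehat G)$ has finitely many orbits of cells. A cell that lies in $E(\sigma)$ but not in $E(\partial\sigma)$, with $\dim\sigma=k$, has dimension $j\leq k+2$. It contributes to $Y'$ a piece $D^j\times\Tset^{d-k}\times\Rset^{k+1}$, attached along the part over $\partial D^j$. Hence $Y'$ is homotopy equivalent to a finite complex $Y$ of dimension at most $d+2$.

Now number the vertices of $K$ by distinct integers $i(w)$. The map $w\mapsto(f(w),i(w))$ embeds $K$ in $\widehat G$ over $G$. By Lemma \ref{sub}, the composition $E(K)\subset E(\widehat G)\to Y'\simeq Y$ is convex. Let $H$ be the image of $\pi_1(E(K))$. The lift $E(K)\to Y_H$ is a $\pi_1$-isomorphism between aspherical complexes, so it is a homotopy equivalence. Finally, $f\circ p$ and $E(K)\to Y'\to G$ both carry each $E(\sigma)$ into the simplex $f(\sigma)$, so they are homotopic.
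\end{proof}

\begin{proof}[Proof of Theorem C]
The complex $K$ is homotopy equivalent to a countable simplicial complex of dimension at most $d$. After subdivision this complex is colored, so it maps to $G=\Delta^d$. Apply Proposition \ref{universal} and Lemma \ref{plus}.
\end{proof}

\section{Surgery and stabilization}\label{surgery}

Coning off $Q$ is a plus construction. In a manifold it can be carried out by a compact modification.

\begin{lemma}\label{modify}
Let $W$ be a connected noncompact smooth $n$-manifold without boundary, $n\geq6$, and let $j:Q\to W$ be a map. Suppose that $q:W\cup_j\Cone(Q)\to K$ is a homotopy equivalence, and that $TW$ is stably isomorphic to $(q|_W)^*\eta$ for a vector bundle $\eta$ over $K$. Then there are a compact modification $L$ of $W$ and a homotopy equivalence $f:L\to K$ such that $TL$ is stably isomorphic to $f^*\eta$.
\end{lemma}

\begin{proof}
By general position we may take $j$ to be an embedding of a simplicial $2$-complex. Let $C$ be a smooth regular neighborhood of its image. Since $q\circ j$ is null-homotopic, $C$ is stably parallelizable, and hence parallelizable because it has nonempty boundary. So $C$ immerses in $\Rset^n$ \cite{Hs}. A generic immersion is injective on the $2$-dimensional spine, so after shrinking $C$ we may regard it also as a submanifold of $S^n$.

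The manifold $C'=S^n\setminus\Int C$ is simply connected by general position and acyclic by Alexander duality, so it is contractible. Put $L=(W\setminus\Int C)\cup_{\partial C}C'$. Then
$$L\ \simeq\ L/C'\ =\ W/C\ \simeq\ W\cup_j\Cone(Q)\ \simeq\ K .$$
Call this equivalence $f$. On $W\setminus\Int C$ it is homotopic to $q$. So the stable class of $TL-f^*\eta$ is trivial there, and is therefore pulled back from $C'/\partial C'$. This quotient is homotopy equivalent to the suspension of the homology sphere $\partial C$, that is, to $S^n$. Every map from the noncompact connected $n$-manifold $L$ to $S^n$ is null-homotopic, so the class vanishes.
\end{proof}

We also need Mazur's stable equivalence theorem \cite{Maz} for manifolds that need not be compact (compare \cite{Si}). We include the argument for that case.

\begin{theo}[Mazur]\label{mazur}
Let $f:L\to V$ be a homotopy equivalence between smooth $n$-manifolds without boundary, such that $f^*TV$ is stably isomorphic to $TL$. Then $L\times\Rset^b$ is diffeomorphic to $V\times\Rset^b$ for all $b\geq n+2$.
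\end{theo}

\begin{proof}
Write $L'=L\times\Rset^b$ and $V'=V\times\Rset^b$. The hypothesis gives a bundle isomorphism $TL'\to TV'$ covering $f$. By general position $f$ is homotopic to an embedding $L\to V'$. The Stiefel manifold of $n$-frames in $\Rset^{n+b}$ is $(n+1)$-connected, so the bundle isomorphism can be deformed to extend the differential of this embedding. It then frames the normal bundle. A tubular neighborhood gives an open embedding $\alpha:L'\to V'$ whose differential is homotopic to the given isomorphism. In the same way, a homotopy inverse gives $\beta:V'\to L'$.

The differentials of $\beta\alpha$ and $\alpha\beta$ are homotopic to the identity through bundle isomorphisms. Use general position on compact parts of the zero sections, the same connectivity, and the uniqueness of tubular neighborhoods. This shows that $\beta\alpha$ and $\alpha\beta$ are isotopic to the inclusion on every compact set.

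Let $\varphi:L'\to V'$ be an open embedding isotopic to $\alpha$, and let $A\subset L'$ and $B\subset V'$ be compact, with $\varphi(A)\subset B$. By isotopy extension there is $\psi$ isotopic to $\beta$ with $\psi\varphi=\mathrm{id}$ on $A$. Likewise there is $\varphi'$ isotopic to $\alpha$ with $\varphi'\psi=\mathrm{id}$ on $B$. Then $\varphi'$ agrees with $\varphi$ on $A$, and its image contains $B$. Repeat this step along exhaustions of $L'$ and $V'$, including each $\psi(B)$ in the next set $A$. The limit is a diffeomorphism.
\end{proof}

\section{Leaves of foliations of codimension one}\label{leaves}

\begin{proof}[Proof of Proposition \ref{foliation}]
Write $\Gamma=\pi_1(N)$ and $\Tset=\Rset^{b+1}/\Zset^{b+1}$. Fix a linear form $\lambda:\Rset^{b+1}\to\Rset$ that is injective on $\Zset^{b+1}$, and a vector $e$ with $\lambda(e)=1$.

\medskip
\noindent{\it Step 1. The suspension.}
The set $\Gamma/H$ is countable and has an invariant order. Choose disjoint open intervals $I_x\subset(0,1)$, $x\in\Gamma/H$, arranged in this order and of total length $1$. Choose also increasing homeomorphisms $h_x:\Rset\to I_x$. The formula
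$$(\gamma,z)\cdot h_x(u)=h_{\gamma x}\bigl(u+\lambda(z)\bigr)$$
defines an action of $\Pi=\Gamma\times\Zset^{b+1}$ by increasing bijections of a dense subset of $[0,1]$. It extends to an action by homeomorphisms of $[0,1]$, and then periodically to $\Rset$ and to $\Rset/\Zset$.

Let $M_0$ be the suspension of this circle action over $N\times\Tset$. It is a compact manifold with a codimension one foliation transverse to the boundary. Its leaves are coverings of $N\times\Tset$.

The intervals $I_x$ sweep out the open saturated set
$$U=\bigl(N_H\times\Rset^{b+1}\times\Rset\bigr)/\Zset^{b+1},\qquad
z\cdot(m,y,u)=\bigl(m,\,y+z,\,u+\lambda(z)\bigr),$$
in which the leaves are given by $u=\mathrm{const}$. Use the linear coordinates $w=u-\lambda(y)$ and $y'=y+we$. Then $z$ fixes $w$ and translates $y'$ by $z$, and $u=\lambda(y')$. Hence
$$U\ \cong\ (N_H\times\Rset)\times\Tset ,$$
and the leaves in $U$ are the products of $N_H\times\Rset$ with the leaves of the linear foliation $\ker\lambda$ of $\Tset$. The latter are copies of $\Rset^b$.

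\medskip
\noindent{\it Step 2. The surgery.}
Suppose that $L$ is obtained by replacing $C$ by $C'$. The set $C\times\Tset\subset U$ is compact and lies in the interior of $M_0$. Replace it by $C'\times\Tset$, foliated by the products of $C'$ with the leaves of $\ker\lambda$. We get a compact foliated manifold $M_1$, with the same boundary as $M_0$, in which $U$ has become $\overline L\times\Tset$. Here $\overline L$ is a manifold with boundary whose interior is $L$. So $M_1$ has leaves $\overline L\times\Rset^b$.

\medskip
\noindent{\it Step 3. Spinning along the boundary.}
Let $S=\partial N\times\Tset$, and let $\widetilde S$ be its preimage in the universal covering of $N\times\Tset$. Then $\partial M_1$ is the quotient of $\widetilde S\times\Rset/\Zset$ by $\Pi$. Choose a smooth compactly supported function $\rho\geq0$ on $\widetilde S$ whose $\Pi$-translates sum to $1$, and put
$$\theta(m,x)=\sum_{g\in\Pi}\rho(gm)\,g(x),\qquad m\in\widetilde S,\ x\in\Rset .$$
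This function is $\Pi$-invariant and smooth in $m$. In the variable $x$ it is an increasing homeomorphism that commutes with $x\mapsto x+1$, and $|\theta(m,x)-x|\leq1$.

Attach to $M_1$ the collar $\partial M_1\times[0,\infty)$ with the product foliation. Each leaf acquires an open collar and so becomes diffeomorphic to its former interior. The map
$$(m,x,s)\longmapsto(m,\phi,s),\qquad\phi=\theta(m,x)+s,$$
identifies the collar with $S\times\Rset/\Zset\times[0,\infty)$. Over a small disc $O\subset S\times\Rset/\Zset$, and for large $s$, the plaques are the graphs $s=\phi-\theta(m,x)$. They depend continuously and monotonically on $x$, and they tend uniformly to $\infty$ as $x\to-\infty$. Add $S\times\Rset/\Zset\times\{\infty\}$ as a union of boundary leaves. The coordinates $(m,\phi,x)\in O\times[-\infty,x_0)$ are foliation charts along these leaves.

We now have a compact manifold with a $C^0$ foliation that has smooth leaves and is tangent to the boundary. Its double is closed and has a leaf diffeomorphic to $L\times\Rset^b$. When $b=0$, this leaf lies in an open saturated set foliated as the product $L\times S^1$, so it is proper and has no holonomy.
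\end{proof}

\begin{proof}[Proof of Theorem B]
Let $K$ be the given complex, and take $Y$, $H$ and $j$ from Theorem C. We may assume that $Y$ is simplicial. Embed it in $\Rset^{2d+5}$ and let $N$ be a smooth regular neighborhood. The manifold $W=(\Int N_H)\times\Rset$ is parallelizable, has dimension $2d+6$, and is homotopy equivalent to $Y_H$. Lemma \ref{modify}, with $\eta$ trivial, gives a compact modification $L$ of $W$ that is homotopy equivalent to $K$. By Proposition \ref{foliation} with $b=0$, $L$ is a proper leaf without holonomy.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $X$ be the Grassmannian of $d$-planes in $\Rset^{2d+1}$, with a fixed triangulation. Let $G$ be the finite connected colored complex whose vertices are the pairs $(x,\ell)$, with $x$ a vertex of $X$ and $\ell$ a color. Its simplices are the sets of pairs whose colors are distinct and whose first coordinates span a simplex of $X$. Let $\xi$ be the pullback to $G$ of the tautological bundle of $X$.

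Choose a colored triangulation $K$ of $V$ so fine that the classifying map of $TV$ has a simplicial approximation $K\to X$. Together with the coloring, this gives a color-preserving simplicial map $f:K\to G$ with $f^*\xi\approx TV$. Take $Y$, $\pi$ and $H$ from Proposition \ref{universal}.

Let $N$ be the disc bundle of $\pi^*\xi$ over a smooth regular neighborhood of $Y$ in $\Rset^{2d+5}$, with its corners smoothed. Then $TN$ is stably isomorphic to the pullback of $\xi$. The manifold $W=(\Int N_H)\times\Rset$ has dimension $n=3d+6$ and is homotopy equivalent to $E(K)$. Under this equivalence $TW$ corresponds stably to $p^*TV$. By Lemmas \ref{plus} and \ref{modify}, some compact modification $L$ of $W$ has a homotopy equivalence to $V$ that pulls $TV$ back to $TL$ stably.

Apply Theorem \ref{mazur} to the $n$-manifolds $L$ and $V\times\Rset^{2d+6}$. It shows that $V\times\Rset^{2d+6+b}$ is diffeomorphic to $L\times\Rset^b$ for every $b\geq3d+8$. The latter manifold is a leaf by Proposition \ref{foliation}. So $V\times\Rset^k$ is a leaf for every $k\geq5d+14$.
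\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem B to a presentation complex of the group.

For (2), take the wedge of the Moore spaces $M(\Zset_p,2)$ over all odd primes $p$. By Theorem B it is homotopy equivalent to a smooth manifold $V$, and by Theorem A some $V\times\Rset^k$ with $k\geq2$ is a leaf. This leaf has one end, and every neighborhood of the end contains a slice $V\times\{y\}$.

For (3), let $V_0$ be the non-leaf of Ghys \cite{Gh}. By Theorem A there is a least $k\geq1$ such that $V_0\times\Rset^k$ is homeomorphic to a leaf. Take $V=V_0\times\Rset^{k-1}$.
\end{proof}

In particular, the non-leaves of \cite{Gh,INTT,AH,SS}, and the exotic ones of \cite{MS1,MS2}, all become leaves of $C^0$ foliations after multiplication by a Euclidean space.

\begin{thebibliography}{99}

\bibitem{AB} J. A. \'Alvarez L\'opez and R. Barral Lij\'o, Bounded geometry and leaves, arXiv:1504.06835.

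\bibitem{ADS} Y. Antol\'{\i}n, W. Dicks and Z. \v{S}uni\'c, Left relatively convex subgroups, in \emph{Topological methods in group theory}, London Math. Soc. Lecture Note Ser. 451, 2018.

\bibitem{AH} O. Attie and S. Hurder, Manifolds which cannot be leaves of foliations, \emph{Topology} 35 (1996), 335--353.

\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller, The topology of discrete groups, \emph{J. Pure Appl. Algebra} 16 (1980), 1--47.

\bibitem{CC} J. Cantwell and L. Conlon, Every surface is a leaf, \emph{Topology} 26 (1987), 265--285.

\bibitem{DS} W. Dicks and Z. \v{S}uni\'c, Orders on trees and free products of left-ordered groups, \emph{Canad. Math. Bull.} 63 (2020).

\bibitem{Gh} \'E. Ghys, Une vari\'et\'e qui n'est pas une feuille, \emph{Topology} 24 (1985), 67--73.

\bibitem{Hi} G. Higman, A finitely generated infinite simple group, \emph{J. London Math. Soc.} 26 (1951), 61--64.

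\bibitem{Hs} M. W. Hirsch, On imbedding differentiable manifolds in Euclidean space, \emph{Ann. of Math.} 73 (1961), 566--571.

\bibitem{INTT} T. Inaba, T. Nishimori, M. Takamura and N. Tsuchiya, Open manifolds which are non-realizable as leaves, \emph{Kodai Math. J.} 8 (1985), 112--119.

\bibitem{KT} D. M. Kan and W. P. Thurston, Every connected space has the homology of a $K(\pi,1)$, \emph{Topology} 15 (1976), 253--258.

\bibitem{Le} I. J. Leary, A metric Kan--Thurston theorem, \emph{J. Topol.} 6 (2013), 251--284.

\bibitem{Mau} C. R. F. Maunder, A short proof of a theorem of Kan and Thurston, \emph{Bull. London Math. Soc.} 13 (1981), 325--327.

\bibitem{Maz} B. Mazur, Stable equivalence of differentiable manifolds, \emph{Bull. Amer. Math. Soc.} 67 (1961), 377--384.

\bibitem{Me} C. Meni\~no Cot\'on, Nonperiodic leaves of codimension one foliations, arXiv:2404.10485.

\bibitem{MS1} C. Meni\~no Cot\'on and P. A. Schweitzer, Exotic open $4$-manifolds which are nonleaves, \emph{Geom. Topol.} 22 (2018), 2791--2816.

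\bibitem{MS2} C. Meni\~no Cot\'on and P. A. Schweitzer, Exotic non-leaves with infinitely many ends, arXiv:1808.08864.

\bibitem{SW} P. Scott and C. T. C. Wall, Topological methods in group theory, in \emph{Homological group theory}, London Math. Soc. Lecture Note Ser. 36, 1979, 137--203.

\bibitem{Si} L. C. Siebenmann, On detecting open collars, \emph{Trans. Amer. Math. Soc.} 142 (1969), 201--227.

\bibitem{So} J. D. Sondow, When is a manifold a leaf of some foliation?, \emph{Bull. Amer. Math. Soc.} 81 (1975), 622--624.

\bibitem{SS} F. S. Souza and P. A. Schweitzer, Manifolds that are not leaves of codimension one foliations, arXiv:1111.2766.

\bibitem{Th} W. P. Thurston, A generalization of the Reeb stability theorem, \emph{Topology} 13 (1974), 347--352.

\end{thebibliography}

\end{document}
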